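\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\Pg}{\mathcal P}
\newcommand{\W}{\mathcal W}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sln}{\mathfrak{sl}(V)}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Regular solutions of the Yang--Baxter equation]
{Regular solutions of the Yang--Baxter equation\\ have genus at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rational, trigonometric and elliptic $6j$-symbols solve the Yang--Baxter
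equation with an additive spectral parameter. We prove that there is no
further level. Any solution that reduces to the identity at the origin, for
a vertex model or for a face model on a finite graph, can be written in
terms of polynomials, exponentials and Jacobi theta functions. No symmetry,
non-degeneracy or classical limit is assumed. As a consequence, we obtain a
quantum analogue of the Belavin--Drinfeld trichotomy.
\end{abstract}

\maketitle

\section{Introduction}

The Yang--Baxter equation goes back to Yang's work on a one-dimensional gas
\cite{y} and Baxter's work on the eight-vertex model \cite{b}. Yang's
solution is rational in the spectral parameter, Baxter's is elliptic, and
between them lies the trigonometric solution of the six-vertex model.

The same three classes organize the theory of $6j$-symbols. Date et al.\
\cite{d} constructed elliptic $6j$-symbols as solutions of the Yang--Baxter
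equation for face models, and Frenkel and Turaev \cite{ft} recognized them
as hypergeometric sums of a new kind. Rosengren \cite{r} gave a uniform
construction of the resulting hierarchy. It has the classical and quantum
$6j$-symbols at the bottom, the rational and trigonometric ones above them,
and the elliptic ones at the top.

One would like to know whether the hierarchy ends there. If $6j$-symbols
are viewed as biorthogonal rational functions \cite{sz}, this asks for an
extension of Leonard's theorem \cite{l}; see \cite{cg} for recent work. We
will take the viewpoint from which they were discovered, and ask whether
the Yang--Baxter equation has solutions that require theta functions of
higher genus. Abelian varieties of higher dimension were considered in this
connection at an early stage \cite{cc}.

For the \emph{classical} Yang--Baxter equation, the answer is given by a
theorem of Belavin and Drinfeld \cite{bd}: any non-degenerate solution for
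a simple Lie algebra is equivalent to a rational, trigonometric or elliptic
one. For the quantum equation, the results that we know of concern special
classes, such as two-state vertex models \cite{k,v,lpr} and dynamical
$R$-matrices of $\mathfrak{gl}_N$ type \cite{ev}. It is often said that an
additive spectral parameter forces genus at most one, since a curve of
higher genus has only finitely many automorphisms. That argument assumes
that the Boltzmann weights lie on an algebraic curve. They need not do so,
as we recall in Section \ref{sex}, and the argument says nothing about a
line winding densely in an abelian variety.

In this paper we answer the question for all \emph{regular} solutions, that
is, solutions that reduce to the identity when the spectral parameter
vanishes. We allow vertex models of any size, face models on any finite
strongly connected graph, and any number of spectral parameters. Our main
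result, Theorem \ref{mt}, says that the weights of such a solution are, up
to a common factor, polynomials in linear functions, exponentials, and
Jacobi theta functions and their first derivatives. Several elliptic curves
may occur together, but the solution can then be split into commuting
solutions of rational, trigonometric and elliptic type (Theorem \ref{dt}).
For vertex models with a non-degenerate Hamiltonian only one type occurs,
and we obtain a quantum version of the Belavin--Drinfeld trichotomy
(Theorem \ref{tt}). We do not attempt to list the solutions within each
class.

The overall strategy is that of \cite{bd}. One first reads the equation as
an addition theorem, which places the solution on a commutative algebraic
group, and then shows that its singularities lie on cosets of subgroups.
The second step is the difficult one. In the classical case it follows by
taking residues, using the non-degeneracy. We replace this by a comparison
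of two estimates for the rank of a large rectangular block of vertices. The
two lemmas that prepare for the comparison are modelled on arguments of
Kang, Kashiwara, Kim, Oh and Park for $R$-matrices of quantum affine
algebras \cite{kkko,kkop}, but we will need no representation theory.

Section \ref{sp} fixes the notation and discusses an example. In Section
\ref{sa} we construct the algebraic group, and in Section \ref{ss} we
determine the shape of the singular set. The general results follow in
Section \ref{sm}, and non-degenerate vertex models are treated in Section
\ref{sv}.

\section{Preliminaries}\label{sp}

\subsection{Notation}

As in \cite{r}, we use the theta function
$$\theta(x;p)=\prod_{j=0}^\infty(1-p^jx)(1-p^{j+1}/x),\qquad 0<|p|<1,$$
which satisfies $\theta(px;p)=-\theta(x;p)/x$. Its derivative with respect
to $x$ is denoted $\theta'(x;p)$.

Throughout, $Q$ is a finite directed graph with at least one edge, in which
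any vertex can be reached from any other. Loops and multiple edges are
allowed. Let $V^n$ be the complex vector space with the paths of length $n$
as a basis, and write $V=V^1$. The paths from $\alpha$ to $\beta$ span a
subspace $V^n_{\alpha\beta}$. Concatenation of paths is denoted by
$\otimes$; it is zero if the endpoints do not match.

All operators on $V^n$ are assumed to preserve each $V^n_{\alpha\beta}$.
Accordingly, all subspaces $X\subseteq V^n$ that we meet are direct sums of
subspaces $X_{\alpha\beta}\subseteq V^n_{\alpha\beta}$. An operator $Z$ on
$V^n$ acts on longer paths through their first $n$ edges, and we write
$Z^{(j)}$ for its action on the edges $j+1,\dots,j+n$.

Let $\E$ be the algebra of operators on $V^2$. For $Z\in\E$ we put
$Z_i=Z^{(i-1)}$, so that $Z_i$ and $Z'_j$ commute when $|i-j|\geq 2$. The
group $\Pg=\E^\times/\C^\times$ is an affine algebraic group, and $[Z]$
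denotes the class of $Z$ in $\Pg$.

By a \emph{regular solution} we mean a holomorphic map $W$, from a
neighbourhood of $0\in\C^d$ to $\E$, such that $W(0)=1$ and
\begin{equation}\label{ybe}
W_1(u)\,W_2(u+v)\,W_1(v)=W_2(v)\,W_1(u+v)\,W_2(u).
\end{equation}
The terminology is that of \cite{ks}. Since \eqref{ybe} is linear in each
of $W(u)$, $W(v)$ and $W(u+v)$, it only depends on their classes in $\Pg$.

The matrix elements of $W$ are the weights of a face model, with the
vertices of $Q$ as heights, and \eqref{ybe} is the star-triangle relation.
If $Q$ has a single vertex, then $V^n=V^{\otimes n}$ and we have a
\emph{vertex model}. In that case $R=PW$, with $P$ the flip of
$V\otimes V$, satisfies
$$R_{12}(u)R_{13}(u+v)R_{23}(v)=R_{23}(v)R_{13}(u+v)R_{12}(u),\qquad R(0)=P.$$

\subsection{An example: the restricted SOS model}\label{sex}

Let $Q$ have vertices $1,\dots,\kappa-1$, where $\kappa\geq 4$, and edges
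$a\rightarrow a\pm1$. Put $q=e^{2\pi i/\kappa}$ and
$\langle u\rangle=q^{-u/2}\theta(q^u;p)$. Denoting a path by its sequence
of vertices, the solution of Andrews, Baxter and Forrester \cite{abf} is
\begin{align*}
W(u)(a,a\pm1,a\pm2)&=\frac{\langle 1+u\rangle}{\langle 1\rangle}\,
(a,a\pm1,a\pm2),\\
W(u)(a,a\pm1,a)&=\frac{\langle a\mp u\rangle}{\langle a\rangle}\,
(a,a\pm1,a)
+\frac{\langle u\rangle\langle a\mp1\rangle}
{\langle 1\rangle\langle a\rangle}\,(a,a\mp1,a).
\end{align*}
These weights are the simplest elliptic $6j$-symbols. The higher symbols
$W_{NN}$ of \cite{d} give regular solutions on other graphs; see
\cite[Section 5.2]{r} for their relation to biorthogonal functions.

Here the points $[W(u)]$ lie on an algebraic curve, since the quotients of
the weights are elliptic functions for a common lattice. The determinant of
$W(u)$ is a product of factors $\langle 1\pm u\rangle/\langle1\rangle$.
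Thus, $W$ fails to be invertible at finitely many points of an elliptic
curve $E$.

Now take the tensor product of two such solutions, on a component of the
product graph, with non-isogenous curves $E_1$ and $E_2$. This is again a
regular solution, but its weights satisfy fewer algebraic relations. The
spectral parameter runs along a Zariski dense line in $E_1\times E_2$. The
solution extends to that surface, and it is singular along finitely many
curves $\{x\}\times E_2$ and $E_1\times\{x\}$. Using more factors, one
obtains varieties of any dimension.

The problem is to decide whether $E_1\times E_2$ could be replaced by, say,
the Jacobian of a generic curve of genus two, with singularities along
translates of the theta divisor. We shall see that it cannot. What makes
the product possible is that its singular curves are cosets of subgroups.

\begin{remark}
Neither regularity nor additivity can simply be omitted. Any diagonal
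matrix $R(u)$ solves the Yang--Baxter equation for vertex models, whatever
functions are placed on the diagonal. The chiral Potts model \cite{amp}
lives on a curve of higher genus, but its weights do not depend on a
difference of spectral parameters.
\end{remark}

\section{The addition theorem}\label{sa}

Regularity enters this section through the following observation.

\begin{lemma}\label{sl}
If $Z\in\E$ satisfies $Z_1=Z_2$ on $V^3$, then $Z$ is a scalar.
\end{lemma}

\begin{proof}
For any path $efg$ we have $Z(ef)\otimes g=e\otimes Z(fg)$. A path of
length two can be prolonged in both directions, so $Z$ changes neither of
its edges. Thus $Z(ef)=\zeta(ef)\,ef$, where $\zeta(ef)=\zeta(fg)$. Any two
paths of length two are contained in a common path. Hence $\zeta$ is
constant.
\end{proof}

Consider
\begin{equation}\label{le}
F_1Z_2F'_1=F'_2Z_1F_2,\qquad F,F',Z\in\E,
\end{equation}
as a system of linear equations for $Z$. When $F=F'=1$, the solution space
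is spanned by $1$. Select $\dim\E-1$ of the equations that are independent
at that point, and solve them by Cramer's rule. This gives a rational map
$\mu:\Pg\times\Pg\dashrightarrow\Pg$, defined at $(1,1)$, such that any
regular solution satisfies
$$[W(u+v)]=\mu\big([W(u)],[W(v)]\big)$$
for small $u$ and $v$. We may equally well solve \eqref{le} for $F'$,
starting from $F=Z=1$. This gives a rational map $\nu$, defined at $(1,1)$,
with
$$[W(v)]=\nu\big([W(u)],[W(u+v)]\big).$$

Fix a regular solution, and let $X$ be the Zariski closure in $\Pg$ of the
points $[W(u)]$, with $u$ in a small ball. By the identity theorem, $X$ is
irreducible, and any proper subvariety of $X^n$ pulls back to a proper
analytic subset of the $n$th power of the ball. Identities between rational
maps on $X^n$ may therefore be checked on the points $[W(u)]$. It follows
that $\mu$ restricts to a commutative and associative rational map
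$X\times X\dashrightarrow X$. Moreover, $(x,y)\mapsto(x,\mu(x,y))$ is
birational, with inverse $(x,z)\mapsto(x,\nu(x,z))$.

We now apply a theorem of Weil \cite{w}. It says that if $\mu$ is an
associative rational composition on an irreducible variety $X$, and if both
$(x,y)\mapsto(x,\mu(x,y))$ and $(x,y)\mapsto(\mu(x,y),y)$ are birational,
then there is a connected algebraic group $G$ and a birational map
$\W:G\dashrightarrow X$ that carries the group law to $\mu$. In our case
$G$ is commutative, and we write it additively.

The map $\phi(u)=\W^{-1}([W(u)])$ is holomorphic outside a proper analytic
subset, and $\phi(u+v)=\phi(u)+\phi(v)$ for generic small $u$ and $v$.
Fixing a generic $v$, the formula $\phi(u)=\phi(u+v)-\phi(v)$ shows that
$\phi$ is holomorphic at $0$. It is then a local homomorphism, and extends
to a homomorphism $\C^d\rightarrow G$ with Zariski dense image.

Similarly, we have $\W(g)=\nu(\W(a),\W(a+g))$ as rational maps on
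$G\times G$. If $a=\phi(u)$ with $u$ small and generic, the right-hand side
is defined at $(a,0)$ and takes the value $[W(0)]=1$ there. Thus $\W$ is
defined at $0$. Finally, $\W$ satisfies \eqref{ybe} for generic $u,v\in G$,
since the image of $\phi$ is dense.

Let us say that $(G,\W)$ is an \emph{algebraic solution} if $G$ is a
connected commutative algebraic group and $\W:G\dashrightarrow\Pg$ is a
rational map, defined at $0$, that satisfies $\W(0)=1$ and \eqref{ybe}. We
have proved the following result.

\begin{proposition}\label{ap}
For any regular solution $W$, there is an algebraic solution $(G,\W)$ with
$\W$ generically injective, and a holomorphic homomorphism
$\phi:\C^d\rightarrow G$ with Zariski dense image, such that
$[W(u)]=\W(\phi(u))$ near $u=0$.
\end{proposition}

\section{Singularities}\label{ss}

\subsection{The singular set}

Let $(G,\W)$ be any algebraic solution. Since $G$ is smooth, near each
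point we can write $\W=[w]$, where the matrix elements of $w$ are regular
functions without common factor. We call $w$ a \emph{representative}. It is
unique up to a non-vanishing scalar factor. By continuity, representatives
satisfy \eqref{ybe} also at points where they are not invertible.

The equation $\det w=0$ defines a subset $\Delta\subseteq G$, which we call
the \emph{singular set}. It is a hypersurface, possibly empty, that does
not contain $0$. On $G\setminus\Delta$, the map $\W$ is a morphism to
$\Pg$.

\begin{theorem}\label{ct}
Each irreducible component of $\Delta$ is a coset of a connected algebraic
subgroup of codimension one in $G$.
\end{theorem}

For the rest of this section we fix a component $D$. We choose a smooth
point $z$ of $\Delta$ that lies on $D$, and a representative $S$ near $z$,
such that
\begin{enumerate}
\item $S(z)\neq 0$;
\item for each $m$, the subspace
$$I_m(x)=\im\big(S_m(x)\dotsm S_1(x)\big)\subseteq V^{m+1}$$
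has constant dimension for $x\in D$ close to $z$.
\end{enumerate}
This is possible, since only countably many proper subvarieties of $D$ have
to be avoided. We let $W$ denote a representative near $0$, with $W(0)=1$.
For $y$ close to $0$ and $x$ close to $z$, the operator $W(y)$ is
invertible, and $S(x)$ is invertible unless $x\in D$. Moreover,
\begin{subequations}\label{sy}
\begin{align}
W_1(y)S_2(x+y)S_1(x)&=S_2(x)S_1(x+y)W_2(y),\label{sya}\\
S_1(x)S_2(x+y)W_1(y)&=W_2(y)S_1(x+y)S_2(x).\label{syb}
\end{align}
\end{subequations}

\subsection{Rectangular blocks}

It helps to think of each edge of a path as a line labelled by a point of
$G$. Two neighbouring lines with labels $a$ and $b$ are crossed by the
operator with argument $b-a$.

Let $a_1,\dots,a_k$ be close to $0$ and $b_1,\dots,b_l$ close to $z$. We
define $B(a_1,\dots,a_k;b_1,\dots,b_l)$, an operator on $V^{k+l}$, by
crossing all the first $k$ lines with all the last $l$ lines. Explicitly,
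it is the product of the factors
$$S_{i+j-1}(b_j-a_i),\qquad 1\leq i\leq k,\quad 1\leq j\leq l,$$
where the factor $(i,j)$ is applied after the factors $(i+1,j)$ and
$(i,j-1)$. All such orderings give the same product. Collecting the factors
with the same $j$ gives
\begin{equation}\label{col}
B(a;b_1,\dots,b_l)=C(a;b_l)^{(l-1)}\dotsm C(a;b_1),
\end{equation}
where $a=(a_1,\dots,a_k)$ and
$$C(a;b)=S_1(b-a_1)\dotsm S_k(b-a_k).$$
We may also collect the factors with the same $i$. The ones applied last
are then
\begin{equation}\label{row}
S_l(b_l-a_1)\dotsm S_1(b_1-a_1).
\end{equation}

By repeated use of \eqref{sya},
$$W_j(b_{j+1}-b_j)\,B(a;\dots,b_j,b_{j+1},\dots)
=B(a;\dots,b_{j+1},b_j,\dots)\,W_{k+j}(b_{j+1}-b_j),$$
and \eqref{syb} gives a similar identity for interchanging $a_i$ and
$a_{i+1}$. Consequently, the rank of $B$ on each $V^{k+l}_{\alpha\beta}$ is
a symmetric function of the $a_i$, and also of the $b_j$.

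We will write $0^k$ and $z^l$ for constant sequences. Our first lemma says
that a block cannot be too degenerate.

\begin{lemma}\label{nl}
Let $k,l\geq1$. For any non-zero $x\in V^k$, there is a path $\gamma$ of
length $l$ such that $B(0^k;z^l)(x\otimes\gamma)\neq0$.
\end{lemma}

\begin{proof}
Put $C=C(0^k;z)$ and
$$N=\{x\in V^k;\ C(x\otimes V)=0\}.$$
We first show that $N$ is either $0$ or $V^k$. For $c$ close to $0$, let
$C_c=W_1(c)\dotsm W_k(c)$. By \eqref{syb},
$$S_1(z-c)\,C^{(1)}\,C_c=C_c^{(1)}\,C\,S_{k+1}(z-c).$$
The right-hand side vanishes on $N\otimes V^2$. For generic $c$ the
operator $S(z-c)$ is invertible, so $C^{(1)}C_c$ vanishes on
$N\otimes V^2$. Letting $c\rightarrow0$, we find that the same is true for
$C^{(1)}$. This means that $N\otimes V\subseteq V\otimes N$, and by
iteration $N\otimes V^n\subseteq V^n\otimes N$ for all $n$.

Suppose that $0\neq x\in N_{\alpha\beta}$, and let $\gamma$ be any path of
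length $k$. Choose a path $\gamma'$ from $\beta$ to the starting point of
$\gamma$. Then $(x\otimes\gamma')\otimes\gamma\in V^n\otimes N$, where $n$
is the length of $x\otimes\gamma'$. Since $x\otimes\gamma'\neq0$, it
follows that $\gamma\in N$. Thus $N=V^k$.

Next we show that $C\neq 0$. Reversing the direction of all paths
interchanges \eqref{sya} and \eqref{syb}. The mirror image of the case
$k=1$ therefore shows that $\{y\in V;\ S(z)(V\otimes y)=0\}$ is either $0$
or $V$. It is $0$, because $S(z)\neq0$. Hence, for any non-zero $y\in V^n$,
$n\geq 1$, there is an edge $e$ with $S_1(z)(e\otimes y)\neq0$. Using this
$k$ times gives $C\neq0$.

We conclude that $N=0$. Thus, for any non-zero $y\in V^{j+k}$, there is an
edge $e$ with $C^{(j)}(y\otimes e)\neq0$. In view of \eqref{col}, the lemma
follows by using this $l$ times.
\end{proof}

The second lemma says that a line which has passed through enough singular
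crossings is not affected by one more.

\begin{lemma}\label{il}
There is an integer $m\geq 1$ such that $S_{m+1}(y)$ is injective on
$I_m(x)\otimes V$ for all $x\in D$ and $y\in G$ sufficiently close to $z$.
\end{lemma}

\begin{proof}
By the choice of $z$, the space $I_m(x)$ depends continuously on $x$. It is
therefore enough to treat the case $x=y=z$. We write $I_m=I_m(z)$ and
$I_0=V$.

Let $c(t)$ be a one-parameter subgroup of $G$ such that $z+c(t)\notin D$
for small $t\neq0$, and put
$$F_m(t)=W_1(c(t))\dotsm W_m(c(t))\,S_{m+1}(z+c(t)).$$
With $T=S_m(z)\dotsm S_1(z)$, it follows from \eqref{sya} that
$$F_m(t)\,T=T^{(1)}\,S_1(z+c(t))\,W_2(c(t))\dotsm W_{m+1}(c(t)).$$
Thus, for small $t\neq0$, $F_m(t)$ maps $I_m\otimes V$ bijectively onto
$V\otimes I_m$. Let $e_m\geq0$ be the order of the pole at $t=0$ of the
restriction of $F_m(t)^{-1}$ to $V\otimes I_m$, and let
$$N_m=\lim_{t\rightarrow0}t^{e_m}F_m(t)^{-1}\big|_{V\otimes I_m}.$$

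We claim that $e_m>0$ implies $e_{m+1}<e_m$. Note first that
$$I_{m+1}=S_{m+1}(z)(I_m\otimes V)=F_m(0)(I_m\otimes V)
\subseteq V\otimes I_m.$$
On $I_m\otimes V$ we have $N_mF_m(0)=\lim_{t\rightarrow 0}t^{e_m}=0$, so
$N_m$ vanishes on $I_{m+1}$. Moreover,
$$F_{m+1}(t)^{-1}=\big(F_m(t)^{-1}\big)^{(1)}\,W_1(c(t))^{-1}.$$
The space $V\otimes I_{m+1}$ is contained in $V^2\otimes I_m$, which is
preserved by $W_1$. On $V\otimes I_{m+1}$, we therefore have
$t^{e_m}F_{m+1}(t)^{-1}\rightarrow N_m^{(1)}=0$. This proves the claim.

It follows that $e_m=0$ for some $m$. Then $N_mF_m(0)$ is the identity on
$I_m\otimes V$, so $F_m(0)=S_{m+1}(z)$ is injective there. Since $S(z)$ is
not injective, $m\geq1$.
\end{proof}

\subsection{Comparison of ranks}

The idea of the proof is now as follows. If $D$ were not a coset, we could
find lines $a_i$ and $b_j$ such that only the crossings with $i=j$ are
singular. Each of them would reduce the rank of the block by a fixed
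proportion. However, a bounded number of other lines can account for all
these singularities at once, and by Lemma \ref{nl} they reduce the rank
only by a bounded factor.

\begin{proof}[Proof of \emph{Theorem \ref{ct}}]
If $x-x'+y\in D$ for all $x,x',y\in D$, then $D-z$ is an irreducible closed
subgroup of codimension one, and we are done. We assume that this is not
the case and derive a contradiction. Since $D^3$ is irreducible, we then
have
\begin{equation}\label{gen}
x-x'+y\notin D\quad\text{for all $(x,x',y)$ in a dense open subset of }D^3.
\end{equation}

We need a way to measure ranks. The determinant of $S$ is the product of
its determinants on the spaces $V^2_{\alpha\beta}$. One of these, say the
one on $V^2_{oo'}$, vanishes identically on $D$ near $z$. Let $M$ be the
adjacency matrix of $Q$, and let $\rho$ be a positive Perron--Frobenius
vector, $M\rho=\lambda\rho$. For $X\subseteq V^n$, we put
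$$\delta(X)=\lambda^{-n}\sum_\beta\rho_\beta\dim X_{o\beta}.$$
(For vertex models, this is proportional to $\dim X/\dim V^n$.) Then
$\delta(X\otimes V)=\delta(X)$. Applying an operator to $X$ cannot increase
$\delta(X)$, and does not change it if the operator is injective on $X$.

We write $\delta(a;b_1,\dots,b_l)=\delta(\im B(a;b_1,\dots,b_l))$. This
function is lower semicontinuous, and it is symmetric in the $a_i$ and in
the $b_j$. By \eqref{col}, it cannot increase when a point is added to the
$b_j$.

Let $m$ be as in Lemma \ref{il}, and let $n_m=\dim V^m$. By Lemma \ref{nl},
the map $x\mapsto(B(0^k;z^m)(x\otimes\gamma))_\gamma$ is injective, where
$\gamma$ runs over the $n_m$ paths of length $m$. There are at least
$\lambda^k\rho_o/\max\rho$ paths of length $k$ that start at $o$. Hence
\begin{equation}\label{lb}
\delta(0^k;z^m)\geq\varepsilon,\qquad
\varepsilon=\frac{\rho_o\min\rho}{\lambda^m\,n_m\max\rho},
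\end{equation}
for all $k$.

Let $\tilde M$ be the matrix obtained from $M^2$ by subtracting $1$ from
the entry $(o,o')$. On the set of vertices that can be reached from $o$ in
an even number of steps, $M^2$ is irreducible with spectral radius
$\lambda^2$. By the Perron--Frobenius theorem, $\tilde M$ has strictly
smaller spectral radius on that set. We may therefore fix $k$ so large that
\begin{equation}\label{kc}
\lambda^{-2k}(\tilde M^k\rho)_o<\varepsilon.
\end{equation}

Now choose $x_1,\dots,x_k,y_1,\dots,y_k\in D$ close to $z$, and put
$$a_i=z-x_i,\qquad b_i=a_i+y_i.$$
Then $z-a_i=x_i$ and $b_i-a_i=y_i$ lie on $D$. By \eqref{gen}, we can
arrange that
$$b_j-a_i=x_i-x_j+y_j\notin D,\qquad i\neq j,$$
while keeping all the points as close to $z$ as we like. In particular, we
may assume that Lemma \ref{il} applies to each pair $(x_i,y_i)$ and, by
\eqref{lb} and semicontinuity, that
\begin{equation}\label{e1}
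\delta(a;z^m)\geq\varepsilon.
\end{equation}

In $B(a;b_1,\dots,b_k)$, we apply first the factors with $i>j$, then those
with $i=j$ and finally those with $i<j$. The first and last groups are
invertible. The middle group is
$S_1(y_1)S_3(y_2)\dotsm S_{2k-1}(y_k)$, with image
$\im S(y_1)\otimes\dots\otimes\im S(y_k)$. Since
$\dim(\im S(y_i))_{\alpha\beta}\leq\tilde M_{\alpha\beta}$, we obtain from
\eqref{kc} that
\begin{equation}\label{e2}
\delta(a;b_1,\dots,b_k)<\varepsilon.
\end{equation}

Finally, we claim that
\begin{equation}\label{e3}
\delta(a;b_1,\dots,b_{i-1},z^m,b_i)=\delta(a;b_1,\dots,b_{i-1},z^m),
\qquad 1\leq i\leq k.
\end{equation}
By symmetry, we may reorder $a$ so that $a_i$ comes first. Let $l=i-1+m$.
In view of \eqref{row}, the image of $B(a;b_1,\dots,b_{i-1},z^m)$ is then
contained in $V^{i-1}\otimes I_m(x_i)\otimes V^{k-1}$. It suffices to show
that $C(a;b_i)^{(l)}$ is injective on
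$$Y=V^{i-1}\otimes I_m(x_i)\otimes V^{k}.$$
This operator is $S_{l+1}(y_i)$, preceded by factors $S(b_i-a_j)$ with
$j\neq i$. Those factors are invertible and act on the last $k$ edges, so
they preserve $Y$. By Lemma \ref{il}, $S_{l+1}(y_i)$ is injective on $Y$.
This proves \eqref{e3}.

Using \eqref{e3} and the symmetry $k$ times gives
$$\delta(a;z^m)=\delta(a;b_1,\dots,b_k,z^m)\leq\delta(a;b_1,\dots,b_k),$$
which contradicts \eqref{e1} and \eqref{e2}.
\end{proof}

We can already answer the question raised in Section \ref{sex}.

\begin{corollary}
If $(G,\W)$ is an algebraic solution and $G$ is a simple abelian variety of
dimension at least two, then $\W$ is constant.
\end{corollary}

\begin{proof}
Such a group has no algebraic subgroup of codimension one, so $\Delta$ is
empty. Then $\W$ is a morphism from a complete variety to an affine one.
\end{proof}

\section{Rational, trigonometric and elliptic solutions}\label{sm}

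\subsection{Reduction to genus one}

We recall some facts on a connected commutative complex algebraic group
$G$; see \cite{br,se}. It has a largest connected affine subgroup $L$,
which is a product of copies of $\C^\times$ and $\C$, and $G/L$ is an
abelian variety. It also has a connected subgroup on which all regular
functions are constant, such that the quotient is affine. If $\dim G=1$,
then $G=\C/\Gamma$ with $\Gamma$ discrete of rank $0$, $1$ or $2$,
corresponding to $\C$, $\C^\times$ and an elliptic curve.

Let $G$, $\W$ and $\phi$ be as in Proposition \ref{ap}. Let $H_i$ be the
subgroups whose cosets make up $\Delta$, and let $K$ be the identity
component of their intersection. If $\Delta$ is empty, we put $K=G$.

\begin{lemma}\label{kl}
The group $K$ is affine, and $G/L$ is isogenous to a product of elliptic
curves.
\end{lemma}

\begin{proof}
Let $K'\subseteq K$ be a connected subgroup with only constant regular
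functions, such that $K/K'$ is affine. The set $G\setminus\Delta$ is a
union of cosets of $K'$, and $\W$ is a morphism from it to the affine
variety $\Pg$. Thus $\W$ is constant on these cosets. Since $\W$ is
generically injective, $K'=0$.

Let $J$ be the set of $i$ for which $G/H_i$ is an elliptic curve, and let
$N$ be the identity component of the kernel of
$G\rightarrow\prod_{i\in J}G/H_i$. Clearly $L\subseteq N$. On the other
hand, $N$ maps to the affine group $\prod_{i\notin J}G/H_i$, and the
identity component of the kernel is $K$. Hence $N$ is affine, so $N=L$.
Thus $G/L$ maps with finite kernel to a product of elliptic curves, and the
result follows from Poincar\'e's reducibility theorem.
\end{proof}

The rational functions on such a group are classical. To describe them, fix
linear forms $\ell_1,\dots,\ell_r$ on $\C^d$ and nomes $p_1,\dots,p_r$, and
consider the functions
\begin{equation}\label{gf}
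\ell(u),\qquad e^{\ell(u)},\qquad\theta(ce^{\ell_j(u)};p_j),\qquad
\theta'(ce^{\ell_j(u)};p_j),
\end{equation}
where $\ell$ is an arbitrary linear form and $c\in\C^\times$.

\begin{lemma}\label{fl}
Let $G$ be a connected commutative algebraic group such that $G/L$ is
isogenous to a product of $r$ elliptic curves, and let
$\phi:\C^d\rightarrow G$ be a holomorphic homomorphism with Zariski dense
image. Then $\ell_j$ and $p_j$ can be chosen so that, for any rational
function $F$ on $G$, $F\circ\phi$ is a quotient of polynomials in the
functions \eqref{gf}. If $r=1$, we may assume that
$\phi^{-1}(L)=\{u;\ e^{\ell_1(u)}\in p_1^\Z\}$.
\end{lemma}

\begin{proof}
After replacing $G$ by a finite cover, which is not needed when $r\leq1$,
we may assume that $G/L=\prod_j\C^\times/p_j^\Z$. The extensions of an
abelian variety $A$ by $\C^\times$ and by $\C$ are classified by
$\operatorname{Pic}^0(A)$ and $H^1(A,\mathcal O)$, respectively
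\cite[Chapter VII]{se}, and both groups are additive in $A$. This shows
that $G$ is a quotient of $(\C^\times)^r\times(\C^\times)^s\times\C^t$ by
$\Z^r$. In coordinates $(z_j,w_k,v_l)$, the $j$th generator multiplies
$z_j$ by $p_j$, multiplies each $w_k$ by a constant $c_{jk}$, and adds a
constant $c'_{jl}$ to each $v_l$.

The function field of $G$ is generated by the elliptic functions of each
$z_j$, together with the fibre coordinates
$$w_k\prod_{j=1}^r\frac{\theta(c_{jk}z_j;p_j)}{\theta(z_j;p_j)},\qquad
v_l+\sum_{j=1}^rc'_{jl}\,\frac{z_j\theta'(z_j;p_j)}{\theta(z_j;p_j)}.$$
Elliptic functions of $z_j$ are quotients of products of factors
$\theta(cz_j;p_j)$. Along $\phi$, the coordinates $v_l$ are linear forms,
and $z_j$ and $w_k$ are exponentials of linear forms. Since the image of
$\phi$ is dense, no denominator vanishes identically.
\end{proof}

We apply Lemma \ref{fl} to the quotients of matrix elements of $\W$, and
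clear the denominators. We also note that the composition of $\phi$ with
$G\rightarrow G/H_i=\C/\Gamma_i$ is given by a non-zero linear form. This
proves our main result.

\begin{theorem}\label{mt}
Let $W$ be a regular solution of the Yang--Baxter equation. Then there are
linear forms $\ell_1,\dots,\ell_r$, nomes $p_1,\dots,p_r$ and a holomorphic
function $f\not\equiv0$ near the origin, such that every matrix element of
$f(u)W(u)$ is a polynomial in the functions \eqref{gf}.

Moreover, $[W]$ continues to a holomorphic map into $\Pg$ on the complement
of finitely many sets $\{u\in\C^d;\ \ell(u)\in c+\Gamma\}$, where $\ell$ is
a non-zero linear form, $c\in\C$ and $\Gamma$ is a discrete subgroup of
$\C$.
\end{theorem}

\begin{remark}
Weights obtained from $W$ by fusion are, up to normalization, polynomials
in the matrix elements of $W$ at shifted arguments. Thus, the generalized
$6j$-symbols built from any regular solution can also be expressed in the
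functions \eqref{gf}. We have used that $Q$ is finite, so unrestricted face
models are not covered.
\end{remark}

\subsection{Decomposition into pure solutions}

From now on, $d=1$. Let us call a regular solution \emph{pure} if there is
a discrete subgroup $\Gamma\subseteq\C$ such that $[W]$ continues
holomorphically to the complement of finitely many cosets of $\Gamma$, and
one of the following holds.
\begin{itemize}
\item \emph{Rational type}: $\Gamma=0$, and $r=0$ in Theorem \ref{mt}.
\item \emph{Trigonometric type}: $\Gamma$ has rank one, and $r=0$.
\item \emph{Elliptic type}: $r=1$, and
$\Gamma=\{u;\ e^{\ell_1(u)}\in p_1^\Z\}$ is a lattice.
\end{itemize}
Exponentials must be allowed in all three cases, since they can be
introduced by gauge transformations.

The \emph{Hamiltonian} of a regular solution is $\sum_{i=1}^NW_i'(0)$,
acting on closed paths of length $N\geq3$, with the indices read modulo
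$N$.

\begin{theorem}\label{dt}
For any regular solution $W(u)$ in one variable, there is a regular
solution $\tilde W(u_1,\dots,u_n)$ such that $W(u)$ is proportional to
$\tilde W(u,\dots,u)$, and the restriction of $\tilde W$ to each coordinate
axis is pure. In particular, the Hamiltonian of $W$ is, up to a constant,
a sum of commuting Hamiltonians of rational, trigonometric and elliptic
type.
\end{theorem}

\begin{proof}
If $\Delta$ is empty, then $G$ is affine by Lemma \ref{kl}, and $W$ is of
rational type. Otherwise, let $n$ be the codimension of $K$, and number the
subgroups $H_i$ so that $\Lie K=\Lie H_1\cap\dots\cap\Lie H_n$. Write
$\phi(u)=\exp(u\xi)$, and decompose $\xi=\xi_1+\dots+\xi_n$ with
$\xi_j\in\Lie H_i$ for all $i\neq j$, $i\leq n$. Let $\tilde W$ be a
representative of $\W(\exp\sum_ju_j\xi_j)$ with $\tilde W(0)=1$.

Let $G_j$ be the Zariski closure of $\exp(\C\xi_j)$, and $K_j$ the identity
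component of $G_j\cap K$. Then $G_j\subseteq H_i$ for $i\neq j$, $i\leq n$.
Since the image of $\phi$ is dense, $\xi_j\notin\Lie H_j$. Hence $G_j/K_j$
has dimension one, and equals $\C/\Gamma$ with
$\Gamma=\{u;\ \exp(u\xi_j)\in K_j\}$. The set $\Delta\cap G_j$ is closed,
invariant under $K_j$ and does not contain $0$. It thus consists of
finitely many cosets of $K_j$. Since $K_j$ is affine, Lemma \ref{fl}
applies to $G_j$, with $r=1$ if $\Gamma$ is a lattice and $r=0$ otherwise.
This shows that the restriction to the $j$th axis is pure.

For the last statement, let $w$ be a representative near $0\in G$ with
$w(0)=1$. For $\eta,\zeta\in\Lie G$, put $h^\eta=\partial_\eta w(0)$ and
$Z=\partial_\eta\partial_\zeta w(0)$. Take $u=\exp(s\eta)$ and
$v=\exp(t\zeta)$ in \eqref{ybe}. The coefficient of $st$ gives
\begin{equation}\label{so}
[h^\eta_1,h^\zeta_2]+[h^\eta_2,h^\zeta_1]
=(Z-h^\eta h^\zeta)_1-(Z-h^\zeta h^\eta)_2.
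\end{equation}
Summing over the cyclic shifts, we find that $\sum_ih_i^\eta$ and
$\sum_ih_i^\zeta$ commute. It remains to note that $h^\xi=\sum_jh^{\xi_j}$.
\end{proof}

\section{Non-degenerate vertex models}\label{sv}

The tensor product in Section \ref{sex} shows that a regular solution need
not be pure. We will now see that this complication disappears under a
condition similar to that of Belavin and Drinfeld.

Consider a vertex model with $\dim V\geq2$. Any $h\in\End(V\otimes V)$ can
be written
$$h=h^0+x\otimes1+1\otimes y,$$
with a unique $h^0\in\sln\otimes\sln$. We say that $W$ is
\emph{non-degenerate} if $W'(0)^0$ is a non-degenerate tensor. For the
eight-vertex model, this means that the three couplings of the XYZ chain
are non-zero.

\begin{theorem}\label{tt}
If $W$ is a non-degenerate regular solution for a vertex model, then one of
the following holds.
\begin{enumerate}
\item Near $u=0$,
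\begin{equation}\label{ge}
W(u)=\big(e^{ux}\otimes C(u)\big)\,W_0(u)\,\big(1\otimes e^{-ux}\big),
\end{equation}
where $x\in\End(V)$, $C$ is holomorphic with values in $\mathrm{GL}(V)$,
and $W_0$ is a regular solution that is rational in $u$.
\item The same holds, with $W_0$ rational in $e^{cu}$ for some $c\neq 0$.
\item $W$ is of elliptic type. For each $\gamma$ in the lattice $\Gamma$
and each non-singular $u$,
$$[W(u+\gamma)]=\big[\big(A_\gamma\otimes C_\gamma(u)\big)\,W(u)\,
\big(1\otimes A_\gamma^{-1}\big)\big],$$
with $A_\gamma,\,C_\gamma(u)\in\mathrm{GL}(V)$.
\end{enumerate}
\end{theorem}

We will need the following known property of $\sln$. For completeness, we
include a proof.

\begin{lemma}\label{cl}
If linear maps $\Phi$ and $\Psi$ on $\sln$ satisfy $[\Psi x,y]=[x,\Phi y]$
for all $x$ and $y$, then $\Phi$ is a scalar.
\end{lemma}

\begin{proof}
We have
$$\operatorname{tr}(x[\Phi y,y])=\operatorname{tr}([x,\Phi y]y)
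=\operatorname{tr}([\Psi x,y]y)=0,$$
so $[\Phi y,y]=0$ for all $y$. Taking $y$ with distinct eigenvalues, we see
that $\Phi$ preserves every Cartan subalgebra. If $y$ is the traceless part
of an idempotent of rank one, then the Cartan subalgebras containing $y$
intersect in $\C y$, so $y$ is an eigenvector of $\Phi$. These elements
form a connected set, so they have a common eigenvalue, and they span
$\sln$.
\end{proof}

\begin{proof}[Proof of \emph{Theorem \ref{tt}}]
We keep the notation $\xi$ and $h^\eta$ from the proof of Theorem
\ref{dt}. Write $(h^\xi)^0=\sum_ae_a\otimes f_a$, where $(e_a)$ and $(f_a)$
are bases of $\sln$. For $\eta\in\Lie G$, there are linear maps $\Phi$ and
$\Psi$ with
$$(h^\eta)^0=\sum_a\Phi e_a\otimes f_a=\sum_ae_a\otimes\Psi f_a.$$
We take $\zeta=\xi$ in \eqref{so}, and project the first and third tensor
factors onto $\sln$. The right-hand side disappears, and we get
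$$\sum_{a,b}e_a\otimes\big([\Psi f_a,e_b]-[f_a,\Phi e_b]\big)\otimes f_b=0.$$
By Lemma \ref{cl}, $(h^\eta)^0$ is proportional to $(h^\xi)^0$. Thus
$$\hh=\{\eta\in\Lie G;\ (h^\eta)^0=0\}$$
is a hyperplane, which does not contain $\xi$.

Let $\eta\in\hh$, and write $h^\eta=x\otimes1+1\otimes y$. In \eqref{ybe},
take $u=\exp(t\eta)$ and $v=g\notin\Delta$, and differentiate at $t=0$. Let
$w$ be the value of a representative at $g$, and $\dot w$ its derivative in
the direction $\eta$. With subscripts indicating tensor factors, the result
can be written
$$\dot w_{12}w_{12}^{-1}+w_{12}x_2w_{12}^{-1}-x_1
=w_{23}^{-1}(y_2w_{23}+\dot w_{23})-y_3.$$
The left-hand side acts trivially on the third factor and the right-hand
side on the first. Both are therefore equal to $c_2$ for some
$c=c(g)\in\End(V)$. This gives
$$\dot w=(x\otimes1+1\otimes c)w-w(1\otimes x)
=-(y\otimes1)w+w(c\otimes1+1\otimes y).$$
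Integrating, we find that, as long as $g+\exp(t\eta)$ avoids $\Delta$,
\begin{subequations}\label{fw}
\begin{align}
w(g+\exp(t\eta))&=(e^{tx}\otimes C)\,w(g)\,(1\otimes e^{-tx})\label{fwa}\\
&=(e^{-ty}\otimes1)\,w(g)\,(\tilde C\otimes e^{ty}),\label{fwb}
\end{align}
\end{subequations}
where $C$ and $\tilde C$ are invertible and depend holomorphically on $t$
and $g$.

Let $H$ be the Zariski closure of $\exp(\hh)$, a connected subgroup of $G$.
The classes $[A\otimes B]$ form a closed subgroup $\Pi$ of $\Pg$. By
\eqref{fwa} with $g=0$, $\W$ maps a Zariski dense subset of $H$ into $\Pi$.
Since $(h^\xi)^0\neq0$, it does not map $G$ into $\Pi$. Hence $H$ has
codimension one, and $H=\exp(\hh)$.

Next we show that $\Delta$ is invariant under $H$. If not, then by Theorem
\ref{ct} some $\eta\in\hh$ is transversal to a component $D$. Choose $z$
and $S$ as in Section \ref{ss}. We apply \eqref{fwb} to $S$, along a short
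segment in the direction $\eta$ that ends at $z$. Since $S$ is holomorphic
at $z$, the matrix $\tilde C$ has a limit there, which must be singular. If
$v\neq0$ is in its kernel, then $S(z)(v\otimes V)=0$. This contradicts the
case $k=l=1$ of Lemma \ref{nl}.

It follows that $H\subseteq K$, so $H$ is affine by Lemma \ref{kl}.
Moreover, \eqref{fwa} holds for all $t$ and all $g\notin\Delta$, as an
identity in $\Pg$.

Suppose that $G/H$ is affine. Then $G$ is a product of copies of $\C$ and
$\C^\times$, and one of the factors, say $G_0$, is not contained in $H$.
Write $\xi=\xi_0+\eta$ with $\xi_0\in\Lie G_0$ and $\eta\in\hh$. The
solution $\W(\exp(u\xi_0))$ is rational in $u$ if $G_0=\C$, and in some
$e^{cu}$ if $G_0=\C^\times$. Taking $g=\exp(u\xi_0)$ and $t=u$ in
\eqref{fwa}, and absorbing scalar factors into $C$, gives \eqref{ge}.

Otherwise, $G/H$ is an elliptic curve $\C/\Gamma$, where
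$\Gamma=\phi^{-1}(H)$, and $H=L$. The set $\Delta$ consists of finitely
many cosets of $H$, so Lemma \ref{fl} shows that $W$ is of elliptic type.
For $\gamma\in\Gamma$ we have $\phi(\gamma)=\exp(\eta)$ for some
$\eta\in\hh$. The quasi-periodicity is then the case $g=\phi(u)$, $t=1$ of
\eqref{fwa}.
\end{proof}

\end{document}
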